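\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Nodal domains of clamped plates]{Smooth clamped plates obey\\ no nodal domain bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an eigenfunction of a clamped plate with $C^\infty$ boundary can have infinitely many nodal domains. Moreover, for a generic plate bounded by two smooth, strictly convex curves, the number of nodal domains grows faster than any prescribed function of the index along a subsequence.

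Thus no asymptotic version of the theorems of Courant and Pleijel holds for smooth plates. The proof also gives eigenfunctions whose bending moment vanishes on an arc of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

The nodal patterns of a vibrating membrane follow strict rules. The $j$th Dirichlet eigenfunction of the Laplacian has at most $j$ nodal domains \cite{CH} and, in a planar domain, fewer than $0.7\,j$ of them when $j$ is large \cite{Pl}.

For the clamped plate problem
\begin{equation}\label{plate}
\Delta^2u=\lambda u\ \text{ in }\Omega,\qquad u=\partial_\nu u=0\ \text{ on }\partial\Omega,
\end{equation}
Courant's bound is known to fail. The first eigenfunction changes sign in an annulus with a small hole \cite{CDS}, and eigenfunctions may oscillate infinitely often at a corner \cite{Cof,KKM}; see also \cite{GGS}. These examples concern low eigenvalues or singular boundaries. They leave open whether, in a fixed smooth plate, the $j$th eigenfunction has $O(j)$ nodal domains, as the length scale of the oscillations suggests, and even whether it has finitely many. In this paper we answer both questions in the negative.

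Roughly speaking, the reason is the following. Near the boundary, the sign of $u$ is the sign of the bending moment $\Delta u|_{\partial\Omega}$. Since the equation has order four, this moment may be very small on an arc while $\partial_\nu\Delta u$ is not. On such an arc, a slight corrugation of the boundary is reproduced in the sign of $u$.

To state the results, let $\cA$ be the set of planar domains $\Omega=D\setminus\overline B$, where $\overline B\subset D$ and $B$, $D$ are bounded convex domains with $C^\infty$ boundaries of positive curvature. We give $\cA$ the topology of $C^\infty$ convergence of the boundaries. Support functions identify it with an open subset of a Fr\'echet space, so it is a Baire space. We write $\lambda_1\le\lambda_2\le\dots$ for the eigenvalues of \eqref{plate}. Eigenfunctions are real valued, and $\cN(u)$ is the number of connected components of $\{u\ne0\}$.

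\begin{theorem}\label{INF}
The domains for which some eigenfunction of \eqref{plate} has infinitely many nodal domains are dense in $\cA$.
\end{theorem}

\begin{theorem}\label{GEN}
Let $F:\N\to\N$ be any function. For every $\Omega$ in a residual subset of $\cA$, there are infinitely many $j$ such that $\lambda_j$ is simple and its eigenfunction $u_j$ satisfies
$$\cN(u_j)>F(j).$$
\end{theorem}

In particular, there are plates arbitrarily close to a round annulus for which $\limsup_j\cN(u_j)/j=+\infty$. Both theorems come from the construction behind the next one.

\begin{theorem}\label{ARC}
The domains for which some eigenfunction of \eqref{plate} satisfies $\Delta u=0$ on an open arc of $\partial\Omega$ are dense in $\cA$.
\end{theorem}

We point out that the question of whether $u=\partial_\nu u=\Delta u=0$ on an arc forces an eigenfunction to vanish arises in the stabilization of plates by one boundary condition. Holmgren's theorem does not apply, since one of the four Cauchy data is missing. Ortega and Zuazua \cite{OZ} proved this unique continuation property for generic domains. By Theorem~\ref{ARC}, genericity cannot be dropped.

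Courant-type bounds have also been studied for nonlocal operators. For the Dirichlet-to-Neumann map, see \cite{GP,HS}. Counterexamples for this map and for the fractional Laplacian are given in \cite{EPP} and \cite{Fr}. In those examples the index is fixed and the geometry varies, whereas in Theorem~\ref{GEN} the domain is fixed. For the Laplacian, the closest phenomena are the eigenfunctions with infinitely many critical points or superlevel components in \cite{BLS,BCH}. In the positive direction, \cite{BP} gives Courant-type bounds for elliptic operators of any order, provided that one discards the nodal domains on which the eigenfunction is small. The oscillations that we produce have very small amplitude.

Our proof needs a hole in the plate, and it uses perturbations that are not analytic. We do not know whether the same results hold for simply connected plates, or whether $\cN(u_j)=O(j)$ when the boundary is real analytic.

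\medskip

The argument has three steps:
\begin{itemize}
\item Following Lazutkin \cite{La2}, we build an approximate eigenfunction which runs along the outer boundary and vanishes near the hole.
\item By perturbing the outer boundary, we turn it into a true eigenfunction which, near the hole, is close to a small multiple of a wave of our choice. We choose a wave whose moment vanishes to high order at one point.
\item We then move the boundary of the hole, by an iteration of Nash--Moser type \cite{Mo}, until the moment vanishes on an arc. After this, sign changes can be created one at a time.
\end{itemize}

Section~\ref{PRE} contains some auxiliary facts. The first two steps are carried out in Section~\ref{OUT}, and the iteration in Section~\ref{NM}. Theorems~\ref{INF} and~\ref{GEN} are proved in Section~\ref{END}.

\section{Preliminary facts}\label{PRE}

We use standard elliptic estimates for the clamped bilaplacian without further comment; see \cite[Chapter~2]{GGS}. Norms without a subscript are those of $L^2(\Omega)$.

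Let $\Omega=D\setminus\overline B\in\cA$, with $0\in B$. We denote by $\nu$ the unit normal pointing into $\Omega$. We use the coordinates $(s,y)$ near $\partial\Omega$, where $s$ is arclength and $y$ is the signed distance in the direction of $\nu$. Fix $d>0$ such that these coordinates are valid, in two disjoint collars, for $|y|<6d$. Let $\chi(y)$ be a cutoff equal to $1$ for $y\le d$ and to $0$ for $y\ge2d$, and let
$$\cC_j:=\{x\in\overline\Omega:\ \operatorname{dist}(x,B)\le jd\}.$$

For small $h\in C^4(\partial\Omega)$, the map $\Psi_h(s,y):=(s,y+\chi(y)h(s))$, extended by the identity, is a diffeomorphism of $\Omega$ onto a domain $\Omega_h$. A function on one boundary curve is extended by zero to the other. Given $k>0$, we set
$$P:=\Delta^2-k^4,\qquad \cH:=H^4(\Omega)\cap H^2_0(\Omega),$$
$$\cF(h,u):=P_hu:=\big(P(u\circ\Psi_h^{-1})\big)\circ\Psi_h .$$
The coefficients of $P_h+k^4$ are smooth functions of the point and of the derivatives of $h$ up to order four. Hence $\cF$ is a smooth map from an open subset of $C^4(\partial\Omega)\times\cH$ into $L^2(\Omega)$. For smooth $u\in\cH$ we put
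$$T(u):=\partial_y^2u|_{y=0},\qquad Z(u):=\partial_y^3u|_{y=0}.$$
Then $T(u)=\Delta u|_{\partial\Omega}$, and the moment of $u\circ\Psi_h^{-1}$ corresponds to $T(u)$ times a positive function. Also, $\|T(u)\|_{L^\infty}\le C\|u\|_{H^4}$.

Differentiating the identity $P_h(f\circ\Psi_h)=(Pf)\circ\Psi_h$ with respect to $h$, we find, for smooth arguments,
\begin{equation}\label{DF}
D\cF(h,u)(b,\dot u)=P_h(\dot u-X_bu)+X_b(P_hu),\qquad X_b:=\frac{\chi\, b}{1+\chi'h}\,\partial_y .
\end{equation}
If $u\in\cH$ is smooth, then on $\partial\Omega$
\begin{equation}\label{XB}
X_bu=0,\qquad \partial_yX_bu=b\,T(u),\qquad \partial_y^2X_bu=b\,Z(u).
\end{equation}
Moreover, if $\phi\in\cH$, and $w\in H^4(\Omega)$ vanishes on $\partial\Omega$, Green's formula reads
\begin{equation}\label{GR}
\int_\Omega w\,P\phi=\int_\Omega\phi\,Pw+\int_{\partial\Omega}\partial_\nu w\,\Delta\phi .
\end{equation}
Using the multiplier $x\cdot\nabla\phi$ for smooth $\phi\in\cH$, we obtain Rellich's identity
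\begin{equation}\label{RE}
-\frac12\int_{\partial\Omega}(x\cdot\nu)(\Delta\phi)^2=\|\Delta\phi\|^2+k^4\|\phi\|^2-\int_\Omega(x\cdot\nabla\phi)\,P\phi .
\end{equation}
Since $x\cdot\nu\ge0$ on $\partial B$, the moment of an eigenfunction cannot vanish on all of $\partial D$.

We say that $u$ \emph{alternates $n$ times} if there are $n$ points, in order along $\partial B$, at which $\Delta u$ is nonzero with alternating signs.

\begin{lemma}\label{COUNT}
If an eigenfunction $u$ alternates $n$ times, then $\cN(u)>n/2$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be the points. Near $x_i$, the function $u$ has the sign of $\Delta u(x_i)$, so $x_i$ is adjacent to exactly one nodal domain $G_i$, and $G_i\ne G_{i+1}$. Two paths outside $B$ with interlaced endpoints on $\partial B$ must meet. Hence the word $G_1\dots G_n$ has no subsequence of the form $G,G',G,G'$ with $G\ne G'$.

Such a word in $m$ letters has length at most $2m-1$, see \cite{DS}. Indeed, the letter whose first occurrence comes last occurs only once. One deletes it, together with one of its neighbors if these are equal, and argues by induction.
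\end{proof}

The next lemma allows us to make an eigenvalue simple while keeping a given eigenfunction almost unchanged.

\begin{lemma}\label{SIMPLE}
Let $u$ be an eigenfunction in $\Omega\in\cA$, with eigenvalue $k^4$, whose moment has only simple zeros on $\partial D$. Then there are domains tending to $\Omega$ in which $k^4$ is a simple eigenvalue, and whose eigenfunctions, pulled back to $\Omega$, tend to $u$ in $C^\infty$.
\end{lemma}

\begin{proof}
Let $E$ be the eigenspace. The hypothesis is stable under small smooth perturbations, so it suffices to lower the multiplicity when $\dim E>1$. By \eqref{DF}, \eqref{XB} and \eqref{GR},
\begin{equation}\label{HAD}
\int_\Omega\phi\;D\cF(0,\psi)(b,\dot u)=\int_{\partial D}b\,\Delta\psi\,\Delta\phi
\end{equation}
for $\phi,\psi\in E$, $b\in C^\infty(\partial D)$ and $\dot u\in\cH$. Let $Y:=\{\Delta u\,\Delta\phi|_{\partial D}:\phi\in E\}$. By \eqref{RE}, the form $\int_{\partial D}(\Delta u)^2(\Delta\phi)^2$ is positive definite on $E$. Since $P(\cH)=E^\perp$, it follows that $D\cF(0,u)$ maps $Y\times\cH$ onto $L^2(\Omega)$.

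We claim that $(\Delta\phi_0)^2|_{\partial D}\notin Y$ for some $\phi_0\in E$. Otherwise, each $\Delta\phi$ vanishes at the zeros of $\Delta u$ on $\partial D$. The quotients $\Delta\phi/\Delta u$ then form a finite-dimensional space of smooth functions on $\partial D$ which is closed under squaring. Each of them satisfies a polynomial equation, and so is constant. By \eqref{RE} we get $E=\R u$, a contradiction.

Thus there is $b\in C^\infty(\partial D)$ orthogonal to $Y$ but not to $(\Delta\phi_0)^2$. By \eqref{HAD}, $D\cF(0,u)(b,\dot u)=0$ for some $\dot u\in\cH$. The implicit function theorem gives a curve $(h_t,u_t)$ of zeros of $\cF$ through $(0,u)$, with $h_t=tb+o(t)$ in $\R b+Y$.

Suppose that $\dim\ker P_{h_t}\ge\dim E$ along a sequence of nonzero $t\to0$. By elliptic regularity, along a subsequence there are $\phi_t\in\ker P_{h_t}$ tending to $\phi_0$ in $\cH$. Then
$$0=\frac1t\int_\Omega\phi_0\,(P_{h_t}-P)\phi_t\longrightarrow\int_{\partial D}b\,(\Delta\phi_0)^2\ne0,$$
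which is absurd.
\end{proof}

We now fix some terminology for large $k$. A family of functions is \emph{tempered} if each of its $C^l$ norms is bounded by a power of $k$. It is \emph{negligible} if each of these norms is $O(k^{-M})$ for every $M$. The letter $\mathcal E$ stands for any family of linear operators on a curve such that, for each $l$, we have $\|\mathcal Ef\|_{C^l}\le C\|f\|_{C^{l'}}$ with $C$ and $l'$ independent of $k$.

Let $G$ be the interior or the exterior of a smooth closed convex curve. Let $\cY f$ be the bounded solution of $(\Delta-k^2)w=0$ in $G$ with boundary value $f$, and let $\cD f:=-\partial_\nu\cY f$, where $\nu$ points into $G$. The operator $\cD$ is real and symmetric. If $f$ is tempered, then $\cY f$ is tempered, and it is negligible away from $\partial G$.

\begin{lemma}\label{LAYER}
Let $S$ be a real phase on $\partial G$ such that $e^{ikS}$ is single valued. Then
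$$e^{-ikS}\,\cD(e^{ikS}f)=k\kappa f+\mathcal Ef,\qquad \kappa:=\sqrt{1+(\partial_sS)^2}.$$
This is uniform when the curve and $\partial_sS$ vary in $C^\infty$-compact families.
\end{lemma}

\begin{proof}
In the variable $\tilde y=ky$, Taylor's formula gives
$$k^{-2}e^{-ikS}(\Delta-k^2)e^{ikS}\sim\partial_{\tilde y}^2-\kappa^2+\sum_{j\ge1}k^{-j}L_j,$$
where the $L_j$ are differential operators with coefficients smooth in $s$ and polynomial in $\tilde y$. We solve formally by $\sum_jk^{-j}q_j(s,\tilde y)e^{-\kappa\tilde y}$, with $q_0=f$. For $j\ge1$, $q_j$ is a polynomial in $\tilde y$ vanishing at $\tilde y=0$, whose coefficients are differential operators applied to $f$.

Truncate at $j=J$ and multiply by $\chi e^{ikS}$. By the maximum principle and Schauder estimates, the result differs from $\cY(e^{ikS}f)$ in $C^l$ by $O(k^{C_l-J}\|f\|_{C^{l'}})$, with $C_l$ independent of $J$. The claim follows by taking $J$ large.
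\end{proof}

These operators enter as follows. If $(\Delta+k^2)v=0$ and $u:=v-\cY v$, then $Pu=0$ and, on $\partial G$,
\begin{equation}\label{SPLIT}
u=0,\quad \partial_\nu u=(\partial_\nu+\cD)v,\quad \Delta u=-2k^2v,\quad \partial_\nu\Delta u=k^2(\cD-\partial_\nu)v .
\end{equation}

\section{Steering an eigenfunction from the outer boundary}\label{OUT}

We fix $\Omega=D\setminus\overline B\in\cA$. We shall use Lazutkin's theorem on invariant curves \cite{La1}, in its $C^\infty$ form \cite{KP,La2}:

\smallskip
\emph{For every $\vartheta_0>0$ there are a smooth regular counterclockwise parametrization $\gamma:\R/2\pi\mathbb Z\to\partial D$ and a number $\rho\in(0,\pi)$, with $\rho/2\pi$ Diophantine, such that for every $t$ the chords joining $\gamma(t)$ to $\gamma(t\pm\rho)$ make the same angle $\vartheta(t)\in(0,\vartheta_0)$ with $\partial D$.}
\smallskip

The following is a version for plates of Lazutkin's quasimodes. We allow the domain to move slightly, and this takes care of one of the two quantization conditions.

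\begin{lemma}\label{CARRIER}
For $k$ in an unbounded sequence, there are convex domains $D_k\to D$ in $C^\infty$ and real functions $U\in C^\infty(\overline{D_k})$ with the following properties. For each $l$, $\|U\|_{C^l}=O(k^{l+1})$. The function $PU$ is negligible, $U=0$ on $B\cup\cC_4$, and $U=\partial_\nu U=0$ on $\partial D_k$. The moment $\tau:=\Delta U|_{\partial D_k}$ satisfies
\begin{equation}\label{TAU}
|\tau|+|\partial_s\tau|\ge k,\qquad \big|\{|\tau|\le\eta\}\big|\le\eta\quad\text{for all }\eta\in(0,1].
\end{equation}
\end{lemma}

\begin{proof}
Take $\vartheta_0<\pi/2$ so small that the chords avoid $B\cup\cC_5$. Set $\sigma:=\sin\vartheta$ and $\mu:=|\gamma'|\sigma$. Let $\omega(t)=(\cos\theta(t),\sin\theta(t))$ be the direction of the chord from $\gamma(t)$ to $\gamma(t+\rho)$. Then
$$\theta'(t)=\frac{\mu(t)+\mu(t+\rho)}{|\gamma(t+\rho)-\gamma(t)|}>0 .$$
Let $S$ be a primitive of $|\gamma'|\cos\vartheta$, and let $k$ run over the positive multiples of $2\pi/(S(2\pi)-S(0))$. Define
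$$\Phi(x,r):=(x-\gamma(r))\cdot\omega(r)+S(r).$$
The derivative $\partial_r\Phi=(x-\gamma(r))\cdot\omega'(r)$ vanishes exactly when $x$ lies on the line through $\gamma(r)$ and $\gamma(r+\rho)$.

For $x=\gamma(t)$, the critical points are therefore $r=t$ and $r=t-\rho$. Differentiating $\partial_r\Phi=0$ in $t$, we see that $\partial_r^2\Phi$ equals $\theta'(r)\mu(t)$ at the first and $-\theta'(r)\mu(t)$ at the second. The first critical value is $S(t)$. The second has derivative $\omega(t-\rho)\cdot\gamma'(t)=S'(t)$, so it equals $S(t)+A$ for a constant $A$.

Choose $\beta\in[0,\pi)$ with $e^{2i\beta}=e^{ikA-i\pi/2}$, and define $\psi(t)\in(0,\pi/2)$ by
$$\sqrt{1+\cos^2\vartheta}+i\sigma=\sqrt2\,e^{i\psi}.$$
For a real parameter $|c|\le1$, let $D_k$ be bounded by the curve
$$\gamma+\frac{\beta-\psi+\pi/2+c}{k\sigma}\,\nu .$$
Given a smooth periodic function $a$, consider the solution of $(\Delta+k^2)v=0$ given by
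$$v(x):=\sqrt{\frac k{2\pi}}\;e^{-i\beta-i\pi/4}\int_0^{2\pi}e^{ik\Phi(x,r)}\sqrt{\theta'(r)}\,a(r)\,dr .$$
Since $\Phi$ is affine in $x$, passing from $\partial D$ to $\partial D_k$ only multiplies the amplitude by a factor bounded in $C^\infty$. Stationary phase with parameters \cite[Section~7.7]{Ho} gives, on $\partial D_k$,
\begin{equation}\label{VB}
v=i\mu^{-1/2}e^{ikS}\Big(e^{i(c-\psi)}a(t)-e^{-i(c-\psi)}a(t-\rho)+k^{-1}\mathcal Ea\Big).
\end{equation}
The same formula holds for $k^{-1}\partial_\nu v$, with the two main terms multiplied by $i\sigma$ and $-i\sigma$ respectively. By Lemma~\ref{LAYER},
$$(\partial_\nu+\cD)v=i\sqrt2\,k\,\mu^{-1/2}e^{ikS}R_ca,$$
where
$$R_ca=e^{ic}a(t)-e^{-ic}a(t-\rho)+k^{-1}\mathcal E_ca .$$
Here $\mathcal E_c$ is bounded uniformly for $|c|\le1$, and for fixed $k$ it depends continuously on $c$.

Fix $C_*>\sup|\mathcal E_c1|$ and restrict to $|c|\le C_*/k$. Then $R_ca=a(t)-a(t-\rho)+k^{-1}G_ca$, with $G_c$ bounded in the same sense as $\mathcal E$. Let $a_0:=1$. For $j\ge1$, let $z_j$ be the mean of $G_ca_{j-1}$, and let $a_j$ be the solution with mean zero of
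$$a_j(t)-a_j(t-\rho)=z_j-G_ca_{j-1}.$$
Since $\rho/2\pi$ is Diophantine, each $a_j$ is bounded in $C^\infty$. For fixed $J$, the sums $a:=\sum_{j=0}^Jk^{-j}a_j$ and $z:=\sum_{j=1}^Jk^{-j}z_j$ satisfy $R_ca=z+O(k^{-J})$ in $C^\infty$. The number $z$ is continuous in $c$, and $|z-2i\sin c|\le C_*/k$ for large $k$. Hence we can choose $c$ so that $z$ is real.

By \eqref{VB}, on $\partial D_k$ we have
\begin{equation}\label{VB2}
v=\sqrt2\,\mu^{-1/2}e^{ikS}\big(\sigma+O(1/k)\big),
\end{equation}
with the error bounded in $C^\infty$. Green's formula and the symmetry of $\cD$ give
$$0=\operatorname{Im}\int_{\partial D_k}\bar v\,(\partial_\nu+\cD)v\,ds=2k\operatorname{Re}\int_0^{2\pi}\big(1+O(1/k)\big)R_ca\,dt .$$
Therefore $z=O(k^{-J})$, and $R_ca=O(k^{-J})$ in $C^\infty$.

Let $U_0:=\operatorname{Re}(v-\cY v)$. It is negligible on $B\cup\cC_5$, where $\Phi$ has no critical points. We obtain $U$ by subtracting $y\chi(y)\,\partial_\nu U_0(s,0)$ near $\partial D_k$, and multiplying by a cutoff which vanishes on $B\cup\cC_4$ and equals $1$ outside $B\cup\cC_5$. Then $\|U\|_{C^l}=O(k^{l+1/2})$ and $\|PU\|_{C^l}=O(k^{l+5-J})$.

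By \eqref{SPLIT}, \eqref{VB2} and $S'>0$, we have $|\tau|+k^{-1}|\partial_s\tau|\ge c_0k^2$ and $|\partial_s^2\tau|\le Ck^4$. Divide $\partial D_k$ into $O(k)$ arcs of length at most $c_1/k$, with $c_1$ small. On each arc that meets $\{|\tau|\le1\}$ we have $|\partial_s\tau|\ge c_0k^3/4$. This proves \eqref{TAU}. Finally, we let $J$ tend to infinity sufficiently slowly with $k$.
\end{proof}

From now on, $k$ is a large number in this sequence, and the reference domain for $\cH$, $\cF$ and the $L^2$ norm is $\Omega^k:=D_k\setminus\overline B$. Elliptic constants are uniform in $k$, and so are the bounds on the derivatives of $h\mapsto P_h$.

Next we construct the wave that we want to see near the hole. Fix an origin for $s$ on $\partial B$, and let $I^k:=\{|s|\le k^{-2}\}\subset\partial B$.

\begin{lemma}\label{WAVE}
For every integer $m\ge1$ there is a real tempered function $V$ on $\overline{\Omega^k}$ such that $PV$ is negligible, $V=0$ on $\partial\Omega^k$, $\partial_\nu V=0$ on $\partial B$, $|V|\le1$ on $\cC_4$, and
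$$|T(V)|\le k^{-2m},\qquad Z(V)=2+o(1)\qquad\text{on }I^k.$$
\end{lemma}

\begin{proof}
Let $\gamma(s)$ now be the arclength parametrization of $\partial B$. Let $|\xi|\le1/2$ be such that $e^{ik\xi s}$ is single valued, and put $\eta:=\sqrt{1-\xi^2}$. By convexity, the map
$$(s,r)\mapsto\gamma(s)+r\big(\xi\gamma'(s)+\eta\nu(s)\big),\qquad r\ge0,$$
is a diffeomorphism onto $\R^2\setminus B$. Indeed, it is proper, its Jacobian has modulus at least $\eta$, and each point of $\partial B$ has one preimage. The phase $\xi s+r$ has gradient of length one.

We solve the transport equations of geometrical optics along the rays, to any fixed order. This gives an approximate solution $G_+f$ of $(\Delta+k^2)v=0$ such that, on $\partial B$,
$$G_+f=e^{ik\xi s}f,\qquad\partial_\nu G_+f=e^{ik\xi s}(ik\eta f+\mathcal Ef).$$
Replacing $\xi$ by $-\xi$ and conjugating, we get $G_-f$, with $-ik\eta$ in place of $ik\eta$.

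The function $v_\xi:=G_+f+G_-(1-f)$ equals $e^{ik\xi s}$ on $\partial B$. By Lemma~\ref{LAYER} for the exterior of $B$, the condition $(\partial_\nu+\cD)v_\xi=0$ takes the form
$$i\eta(2f-1)+\sqrt{1+\xi^2}+k^{-1}(\mathcal Ef+\mathcal E'1)=0,$$
where $\mathcal E'$ is another operator of the same type as $\mathcal E$. This equation is solved to any order by iteration. Letting the order grow slowly with $k$, we obtain $\|v_\xi\|_{C^l}=O(k^{l+1})$, with $(\Delta+k^2)v_\xi$ and $(\partial_\nu+\cD)v_\xi$ negligible.

Let $\alpha$ be the largest multiple of $2\pi/|\partial B|$ not exceeding $k/4m$. Write $\sin^{2m}x=\sum_{|j|\le m}c_je^{2ijx}$ and set
$$v:=\operatorname{Re}\sum_{|j|\le m}c_j\,v_{2j\alpha/k}.$$
Then $v=\sin^{2m}(\alpha s)$ on $\partial B$. On $I^k$ we have $\cD v=-k(a_m+o(1))$, where
$$a_m:=-\sum_jc_j\kappa_j,\qquad \kappa_j:=\sqrt{1+(j/2m)^2}.$$
The function $\sum_jc_je^{ijx/2m}e^{-\kappa_jy}$ solves $(\Delta-1)w=0$ in the half-plane $y>0$, with boundary value $\sin^{2m}(x/4m)\ge0$. Hopf's lemma at the origin gives $a_m>0$.

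By \eqref{SPLIT}, the function $-(a_mk^3)^{-1}(v-\cY v)$ has the required values of $T$ and $Z$. Here we use that $Z-\partial_\nu\Delta$ is a bounded multiple of $T$ for clamped functions. A negligible correction makes the normal derivative vanish on $\partial B$. Finally, we subtract the solution of $(\Delta-k^2)w=0$ in $D_k$ with the same values on $\partial D_k$, cut off so as to vanish on $\cC_4$.
\end{proof}

We now show that a motion of the outer boundary compensates for all the eigenvalues near $k^4$. Let $E$ be the span of the eigenfunctions of $\Omega^k$ with $|\lambda-k^4|\le1$, and let
$$Y:=\{\tau\,\Delta\phi|_{\partial D_k}:\ \phi\in E\}.$$

\begin{lemma}\label{LIN}
For $b\in Y$ we have $\|b\|_{C^l}\le k^{C_l}\|b\|_{L^2}$. Moreover, given $f\in L^2(\Omega^k)$ and $q\in C^\infty(\partial D_k)$, there are $b\in Y$ and $w\in H^4(\Omega^k)$, depending linearly on $(f,q)$, such that
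$$Pw=f,\quad w=0\text{ on }\partial\Omega^k,\quad\partial_\nu w=0\text{ on }\partial B,\quad\partial_\nu w=q-b\tau\text{ on }\partial D_k,$$
and $\|b\|_{L^2}+\|w\|\le k^C(\|f\|+\|q\|_{L^2})$.
\end{lemma}

\begin{proof}
Let $\phi\in E$ with $\|\phi\|=1$. By elliptic regularity such functions are uniformly tempered, with $\|\nabla\phi\|\le Ck$ and $|\Delta\phi|\le k^5$. Since $\|P\phi\|\le1$, identity \eqref{RE} gives $\int_{\partial D_k}(\Delta\phi)^2\ge1$. By \eqref{TAU}, the set $\{|\tau|\le k^{-11}\}$ contributes at most $1/k$ to this integral. Hence
\begin{equation}\label{GRAM}
\int_{\partial D_k}\tau^2(\Delta\phi)^2\ge k^{-23}\|\phi\|^2\qquad\text{for all }\phi\in E,
\end{equation}
which implies the first claim.

By \eqref{GRAM}, there is a unique $b\in Y$ for which the functional
$$\ell(\phi):=\int_{\Omega^k}f\phi+\int_{\partial D_k}(q-b\tau)\Delta\phi$$
vanishes on $E$, and this $b$ obeys the stated bound. By \eqref{GR} and the Fredholm alternative, the boundary value problem has a unique solution $w$ orthogonal to $\ker P$. By \eqref{GR} again, $w$ is orthogonal to all of $E$. So $w=P\phi$ for some $\phi\in\cH$ with $\|\phi\|\le\|w\|$ and $\|\phi\|_{H^4}\le Ck^4\|w\|$. The identity $\|w\|^2=\ell(\phi)$ gives the bound on $w$.
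\end{proof}

\begin{corollary}\label{CORR}
There is $C_1\ge20$, independent of $k$, with the following property. If $(h,u)$ belongs to
$$\cW:=\big\{(h,u)\in C^4(\partial\Omega^k)\times\cH:\ \|h\|_{C^4}+\|u-U\|_{H^4}<k^{-C_1}\big\},$$
then there is $(b,w)\in Y\times\cH$ such that
$$\cF(h+b,u+w)=0,\qquad\|b\|_{C^4}+\|w\|_{H^4}\le k^{C_1}\|\cF(h,u)\| .$$
\end{corollary}

\begin{proof}
Given $f$, take $(b,w)$ from Lemma~\ref{LIN} with $q=0$. By \eqref{XB}, $\dot u:=w+X_bU$ belongs to $\cH$. By \eqref{DF},
$$D\cF(0,U)(b,\dot u)=f+X_bPU,$$
and $\|b\|_{C^4}+\|\dot u\|_{H^4}\le k^C\|f\|$. Since $PU$ is negligible, $D\cF(0,U)$ has a right inverse $Q:L^2\to Y\times\cH$ of norm at most $k^{C_0}$, for some $C_0>0$.

Within distance $k^{-C_0-6}$ of $(0,U)$, the derivative $D\cF$ varies by at most $k^{-C_0}/2$. Let $C_1:=2C_0+20$. For $(h,u)\in\cW$ we have $\|\cF(h,u)\|\le k^{6-C_1}$. Thus $f\mapsto f-\cF((h,u)+Qf)$ is a contraction of the closed ball of radius $2\|\cF(h,u)\|$ in $L^2$. Its fixed point gives the correction.
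\end{proof}

By a \emph{solution} we shall mean a pair $(h,u)\in\cW$ with $h$ smooth and $\cF(h,u)=0$. Then $u$ is smooth and nonzero, and $u\circ\Psi_h^{-1}$ is an eigenfunction in $(\Omega^k)_h$ with eigenvalue $k^4$.

\begin{proposition}\label{STEER}
Let $M,N\in\N$ and let $V$ be as in Lemma~\ref{WAVE}. Let $\epsilon:=k^{-M'}$, where $M'$ is fixed and sufficiently large. Then, for large $k$, there is a solution $(h_0,u_0)$ with $h_0=0$ on $\partial B$ and
$$\|h_0\|_{C^N}+\|u_0-U\|_{H^4}\le\epsilon^{1/2},\qquad\|u_0-\epsilon V\|_{C^3(\cC_3)}\le\epsilon k^{-M}.$$
\end{proposition}

\begin{proof}
Let $f:=\partial_\nu V|_{\partial D_k}$. With $\eta$ a negative power of $k$, set
$$b_1:=-\frac{f\tau}{\tau^2+\eta^2},\qquad q:=-f-b_1\tau=-\frac{f\eta^2}{\tau^2+\eta^2}.$$
Applying \eqref{TAU} at the level $\eta^{1/2}$, we get $\|q\|_{L^2}\le C\eta^{1/4}\|f\|_{L^\infty}$.

Let $(b_2,w)$ be given by Lemma~\ref{LIN} for the data $(0,q)$. We fix the power defining $\eta$ so that $\|w\|\le k^{-M-5}$. Since $Pw=0$ and $w$ is clamped on $\partial B$, elliptic estimates at scale $1/k$ give $\|w\|_{C^3(\cC_3)}\le Ck^{-M-1}$.

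Put $b:=b_1+b_2$ and $\dot u:=V+w+X_bU$. Both are tempered. On $\partial D_k$ we have $\partial_\nu(V+w)=-b\tau$, so $\dot u\in\cH$. By \eqref{DF}, $D\cF(0,U)(b,\dot u)=PV+X_bPU$ is negligible. Therefore
$$\|\cF(\epsilon b,U+\epsilon\dot u)\|\le\epsilon^2k^C,$$
with $C$ independent of $M'$.

For large $M'$, Corollary~\ref{CORR} gives a correction $(b',w')$ of size at most $\epsilon^2k^{C+C_1}$. We let $h_0:=\epsilon b+b'$ and $u_0:=U+\epsilon\dot u+w'$. The first estimate follows from the first claim of Lemma~\ref{LIN}. On $\cC_4$ we have $u_0=\epsilon(V+w)+w'$ and $Pw'=-\epsilon PV$. Local elliptic estimates for $w'$ then give the second estimate.
\end{proof}

\section{Removing the moment on an arc and proof of Theorem~\ref{ARC}}\label{NM}

By \eqref{XB}, moving $\partial B$ by $g$ changes the moment by about $gZ$, and it violates the clamped condition by $gT$. With $g\approx-T/Z$, the latter error is quadratic in $T$. This is the basis of the following iteration.

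\begin{proposition}\label{ITER}
Let $N\in\N$ and $K:=2N+50$, and let $\mathcal K$ be a bounded subset of $C^\infty(\partial B)$. There is $\Lambda_*$, independent of $k$, with the following property.

Let $\Lambda\ge\max(\Lambda_*,k^{C_1})$ and $0<\epsilon\le\Lambda$. Let $(h_0,u_0)$ be a solution with $h_0|_{\partial B}\in\mathcal K$, whose $\Lambda^{-1}$-neighborhood lies in $\cW$. Assume that $|u_0|\le\epsilon\Lambda$ on $\cC_3$ and that, on an arc $I_0\subset\partial B$ of length at least $\Lambda^{-1/2}$,
$$|T(u_0)|\le\epsilon\Lambda^{-K},\qquad\tfrac32\epsilon\le|Z(u_0)|\le\tfrac52\epsilon .$$
Then there is a solution $(h_0+g+b,u)$, with $g\in C^\infty(\partial B)$ and $b\in Y$, such that $T(u)=0$ and $Z(u)\ne0$ on the middle half of $I_0$, and
$$\|g\|_{C^N}\le\Lambda^{-1},\qquad\|b\|_{C^4}+\|u-u_0\|_{H^4}\le\epsilon\Lambda^{13-K}.$$
\end{proposition}

\begin{proof}
Let $\Lambda_0:=\Lambda$ and $\Lambda_{n+1}:=\Lambda_n^{3/2}$. Let $I_n$ be the arc concentric with $I_0$ of length $(1+2^{-n})|I_0|/2$. Choose cutoffs $\zeta_n$ and $\tilde\zeta_n$ supported in $I_n$, with $\zeta_n=1$ on $I_{n+1}$ and $\tilde\zeta_n=1$ on $\operatorname{supp}\zeta_n$, whose $l$th derivatives are $O(\Lambda_n^l)$. Let $\Pi_n$ be a smooth Fourier truncation on $\partial B$ at frequency $\Lambda_{n+1}$, so that for all $l$
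$$\|\Pi_nf\|_{C^l}\le C_l\Lambda_{n+1}^l\|f\|_{C^0},\qquad\|\Pi_nf-f\|_{C^0}\le C_l\Lambda_{n+1}^{-l}\|f\|_{C^l}.$$
All constants in this proof are independent of $n$, $k$, $\epsilon$ and $\Lambda$.

We construct solutions $(h_n,u_n)$ such that $T_n:=T(u_n)$ and $Z_n:=Z(u_n)$ satisfy
\begin{gather}
\|h_n\|_{C^l(\partial B)}\le A_l\Lambda_n^{l-1}\ \text{ for }l\ge1,\qquad|u_n|\le2\epsilon\Lambda\ \text{ on }\cC_3,\label{H1}\\
\epsilon\le|Z_n|\le3\epsilon\ \text{ on }I_0,\qquad|T_n|\le\epsilon\Lambda_n^{-L}\ \text{ on }I_n,\label{H2}
\end{gather}
with $L=K$ and suitable constants $A_l$. For later use, we estimate one step for any integer $L\ge K$.

After a dilation by $\Lambda_n$, the coefficients of $P_{h_n}$ on $\cC_3$ are bounded in $C^\infty$, by \eqref{H1}. Local Schauder estimates then give
\begin{equation}\label{HIGH}
\|u_n\|_{C^l(\cC_2)}\le C_l\,\epsilon\Lambda_n^{l+1}.
\end{equation}
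We use the resulting bounds on the $C^l$ norms of $T_n$ and $Z_n$, with $l=4L+12$. Interpolation with \eqref{H2} gives
$$\|T_n\|_{C^4(I_n)}\le C\epsilon\Lambda_n^{5-L}.$$
Also, $T^*:=\Pi_n(\tilde\zeta_nT_n)$ and $Z^*:=\Pi_n(\tilde\zeta_nZ_n)$ satisfy
$$|T^*-T_n|+|Z^*-Z_n|\le C\epsilon\Lambda_n^{-2L}\quad\text{on }\operatorname{supp}\zeta_n .$$
In particular $|Z^*|\ge\epsilon/2$ there, and we may define $g_n:=-\zeta_nT^*/Z^*$. By \eqref{H2},
\begin{equation}\label{GN}
\|g_n\|_{C^l}\le C_l\Lambda_n^{-L}\Lambda_{n+1}^l\quad\text{for all }l,
\end{equation}
where these $C_l$ depend only on the cutoffs and on the truncation. Moreover,
\begin{equation}\label{KILL}
|T_n+g_nZ_n|\le C\epsilon\Lambda_n^{-2L}\quad\text{on }I_{n+1}.
\end{equation}

Let $X_{g_n}$ be the vector field in \eqref{DF} at $h=h_n$, and set
$$\dot u:=X_{g_n}u_n-y\chi\,g_nT_n .$$
By \eqref{XB}, $\dot u\in\cH$ and $T(\dot u)=g_nZ_n$. By \eqref{DF},
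$$D\cF(h_n,u_n)(g_n,\dot u)=-P_{h_n}(y\chi\,g_nT_n).$$
The previous estimates give
$$\|g_n\|_{C^4}\le C\Lambda_n^{6-L},\quad\|g_nT_n\|_{C^4}\le C\epsilon\Lambda_n^{11-2L},\quad\|\dot u\|_{C^4}\le C\epsilon\Lambda_n^{12-L}.$$
The operators $P_{h_n+g_n}$ and $P_{h_n}$ differ only on $\cC_2$, and $k^4\le\Lambda_n$. Hence, by Taylor's formula,
\begin{align*}
\|\cF(h_n+g_n,u_n+\dot u)\|&\le Ck^4\|g_nT_n\|_{C^4}+C\|g_n\|_{C^4}^2\|u_n\|_{C^4(\cC_2)}\\
&\qquad+C\|g_n\|_{C^4}\|\dot u\|_{C^4}\\
&\le C\epsilon\Lambda_n^{18-2L}.
\end{align*}
Corollary~\ref{CORR} gives a correction $(b_n,w_n)$ of size at most $C\epsilon\Lambda_n^{19-2L}$. We define
$$h_{n+1}:=h_n+g_n+b_n,\qquad u_{n+1}:=u_n+\dot u+w_n .$$
Then
\begin{equation}\label{INC}
\|b_n\|_{C^4}+\|u_{n+1}-u_n\|_{H^4}\le C\epsilon\Lambda_n^{12-L}.
\end{equation}
By \eqref{KILL} and $L\ge50$, we also have
\begin{equation}\label{GAIN}
|T_{n+1}|\le C\epsilon\Lambda_n^{19-2L}\le\epsilon\Lambda_{n+1}^{-L-1}\quad\text{on }I_{n+1},
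\end{equation}
as soon as $\Lambda_n$ exceeds a constant depending on $L$.

Now take $L=K$ and $\Lambda_*$ large. Summing \eqref{GN} and \eqref{INC}, we see that all the pairs above stay in $\cW$ and that \eqref{H1} persists. The $A_l$ depend only on $\mathcal K$ and on the constants in \eqref{GN}. Interpolating between \eqref{INC}, which controls the $C^2$ norm, and \eqref{HIGH} with $l=4$ at steps $n$ and $n+1$, we get
$$\|u_{n+1}-u_n\|_{C^3(\cC_2)}\le\epsilon\Lambda_n^{-1}.$$
Together with \eqref{GAIN}, this shows that \eqref{H2} persists. So the iteration continues indefinitely.

By \eqref{GAIN} and induction on $L$, for every $L\ge K$ the bound \eqref{H2} holds for all large $n$. Hence, by \eqref{GN}, the series $g:=\sum g_n$ converges in $C^\infty$. The series $b:=\sum b_n$ converges in the finite-dimensional space $Y$, and $u_n$ converges in $H^4$ and in $C^3(\cC_2)$. The limit has the stated properties.
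\end{proof}

\begin{proof}[Proof of Theorem~\ref{ARC}]
Fix $\Omega\in\cA$ and $N\ge7$. Let $K:=2N+50$ and $\Lambda:=k^{C_1+1}$, and choose an integer $M>(C_1+1)K$. Take $V$ from Lemma~\ref{WAVE} with $m=M$, and $(h_0,u_0)$ from Proposition~\ref{STEER}.

If $M'$ and then $k$ are large, the hypotheses of Proposition~\ref{ITER} hold with $I_0=I^k$ and $\mathcal K=\{0\}$. The resulting $b$ satisfies $\|b\|_{C^N}\le k^{C_N}\epsilon$, by Lemma~\ref{LIN}. Enlarging $M'$ if necessary, we obtain for all large $k$ a solution $(h,u)$ such that
\begin{equation}\label{OUTPUT}
\|h\|_{C^N}\le1/k,\qquad T(u)=0\ \text{ and }\ Z(u)\ne0\ \text{ on an arc of }\partial B.
\end{equation}
Since $N$ is arbitrary and $D_k\to D$, the domain $(\Omega^k)_h$ can be placed in any given neighborhood of $\Omega$.
\end{proof}

\section{Creating sign changes and proofs of Theorems~\ref{INF} and~\ref{GEN}}\label{END}

In the next lemma $k$ is fixed. We use one part of the arc to produce a sign change, and we keep another part available for later use.

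\begin{lemma}\label{WIG}
Let $(h,u)$ be a solution with $T(u)=0$ and $Z(u)\ne0$ on an arc $I\subset\partial B$. Given $N\in\N$ and $\eta>0$, there are a solution $(h',u')$, points $x^+<x^-$ in $I$, and an arc $I'\subset I$ to the right of $x^-$, such that
$$\|h'-h\|_{C^N}+\|u'-u\|_{H^4}<\eta,\qquad\pm T(u')(x^\pm)>0,$$
and $T(u')=0$, $Z(u')\ne0$ on $I'$.
\end{lemma}

\begin{proof}
Choose an arc $I_0$ in the right half of $I$ and $\epsilon>0$ such that $\frac74\epsilon\le|Z(u)|\le\frac94\epsilon$ on $I_0$. Choose $x^+<x^-$ and a smooth function $g$, supported in the left half of $I$, with $\pm(gZ(u))(x^\pm)>0$.

Since $gT(u)=0$, we have $X_gu\in\cH$ and $D\cF(h,u)(g,X_gu)=0$. Hence $\cF(h+\delta g,u+\delta X_gu)=O(\delta^2)$ as $\delta\to0^+$. Corollary~\ref{CORR} gives solutions $(h_\delta,u_\delta)$ with
$$T(u_\delta)=\delta\,gZ(u)+O(\delta^2)\quad\text{on }I.$$
As $Y$ is finite dimensional, $h_\delta\to h$ in $C^\infty$, and so $u_\delta\to u$ in $C^\infty$.

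For small $\delta$, Proposition~\ref{ITER} applies to $(h_\delta,u_\delta)$ on $I_0$, with $\Lambda:=\delta^{-3/(2K)}$. It changes $u_\delta$ in $H^4$ by at most $\epsilon\Lambda^{13-K}$, which is $o(\delta)$ because $K\ge50$. Thus the signs at $x^\pm$ survive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{INF}]
We start from a solution satisfying \eqref{OUTPUT} and apply Lemma~\ref{WIG} repeatedly, each time on the arc $I'$ left by the previous step. At the $n$th step we use $N+n$ in place of $N$. We take $\eta\le2^{-n}/k$, and so small that $T$ changes, at each point $x_i^\pm$ with $i<n$, by less than $2^{-n}$ times the absolute value it had after step $i$.

The pairs converge in $C^\infty\times H^4$ to a zero $(h,u)$ of $\cF$ in the closure of $\cW$, with $\|h\|_{C^N}\le2/k$. The moment of the corresponding eigenfunction has alternating signs at
$$x_1^+<x_1^-<x_2^+<x_2^-<\dots$$
By Lemma~\ref{COUNT}, this eigenfunction has infinitely many nodal domains.
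\end{proof}

\begin{proof}[Proof of Theorem~\ref{GEN}]
Let $\mathcal G_n$ be the set of domains in $\cA$ for which, for some $j\ge n$, the eigenvalue $\lambda_j$ is simple and $u_j$ alternates $2F(j)+1$ times. Eigenvalues depend continuously on the domain. So do the pulled-back eigenfunctions of simple eigenvalues, in $C^2$ and up to sign. Hence $\mathcal G_n$ is open. By Lemma~\ref{COUNT} and Baire's theorem, it remains to show that $\mathcal G_n$ is dense.

Take the pair $(h,u)$ from the preceding proof, with $k$ so large that $k^4>\lambda_n((\Omega^k)_h)$. Since $\|h\|_{C^7}\le1$, elliptic regularity gives $\|u-U\|_{C^4}\le k^{11}$. Also $\|u-U\|_{C^2}\le Ck^{-C_1}$, with $C_1\ge20$. By interpolation, $\|u-U\|_{C^3}\le1$. Thus, by \eqref{TAU}, the moment has only simple zeros on the outer boundary.

Let $J$ be the finite set of indices $j$ with $\lambda_j((\Omega^k)_h)=k^4$. All of them exceed $n$. Lemma~\ref{SIMPLE} gives domains arbitrarily close to $(\Omega^k)_h$ in which $k^4$ is a simple eigenvalue, necessarily with index in $J$. Their eigenfunctions tend in $C^2$ to one which alternates arbitrarily many times. So they eventually alternate $2\max_JF+1$ times, and these domains belong to $\mathcal G_n$.
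\end{proof}

\begin{thebibliography}{99}

\bibitem{Fr} \emph{Absence of uniform nodal domain bounds for eigenfunctions of the restricted fractional Laplacian}, preprint (2026), arXiv:2612.37920.

\bibitem{BCH} P. B\'erard, P. Charron and B. Helffer, \emph{Non-boundedness of the number of super level domains of eigenfunctions}, arXiv:1906.03668.

\bibitem{BLS} L. Buhovsky, A. Logunov and M. Sodin, \emph{Eigenfunctions with infinitely many isolated critical points}, Int. Math. Res. Not. (2020), 10100--10113.

\bibitem{BP} L. Buhovsky, J. Payette, I. Polterovich, L. Polterovich, E. Shelukhin and V. Stojisavljevi\'c, \emph{Coarse nodal count and topological persistence}, arXiv:2206.06347.

\bibitem{Cof} C. V. Coffman, \emph{On the structure of solutions to $\Delta^2u=\lambda u$ which satisfy the clamped plate conditions on a right angle}, SIAM J. Math. Anal. \textbf{13} (1982), 746--757.

\bibitem{CDS} C. V. Coffman, R. J. Duffin and D. H. Shaffer, \emph{The fundamental mode of vibration of a clamped annular plate is not of one sign}, in: Constructive Approaches to Mathematical Models, Academic Press, 1979, 267--277.

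\bibitem{CH} R. Courant and D. Hilbert, \emph{Methods of Mathematical Physics, Vol.~I}, Interscience, 1953.

\bibitem{DS} H. Davenport and A. Schinzel, \emph{A combinatorial problem connected with differential equations}, Amer. J. Math. \textbf{87} (1965), 684--694.

\bibitem{EPP} A. Enciso, A. Pistoia and L. Provenzano, \emph{Nonexistence of Courant-type nodal domain bounds for eigenfunctions of the Dirichlet-to-Neumann operator}, preprint (2024).

\bibitem{GGS} F. Gazzola, H.-Ch. Grunau and G. Sweers, \emph{Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, 2010.

\bibitem{GP} A. Girouard and I. Polterovich, \emph{Spectral geometry of the Steklov problem}, J. Spectr. Theory \textbf{7} (2017), 321--359.

\bibitem{HS} A. Hassannezhad and D. Sher, \emph{Nodal count for Dirichlet-to-Neumann operators with potential}, preprint (2021).

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

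\bibitem{KP} V. Kovachev and G. Popov, \emph{Invariant tori for the billiard ball map}, Trans. Amer. Math. Soc. \textbf{317} (1990), 45--81.

\bibitem{KKM} V. A. Kozlov, V. A. Kondrat'ev and V. G. Maz'ya, \emph{On sign variation and the absence of ``strong'' zeros of solutions of elliptic equations}, Math. USSR-Izv. \textbf{34} (1990), 337--353.

\bibitem{La1} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR-Izv. \textbf{7} (1973), 185--214.

\bibitem{La2} V. F. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.

\bibitem{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations. I}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1966), 265--315.

\bibitem{OZ} J. H. Ortega and E. Zuazua, \emph{Generic simplicity of the spectrum and stabilization for a plate equation}, SIAM J. Control Optim. \textbf{39} (2000), 1585--1614.

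\bibitem{Pl} \AA. Pleijel, \emph{Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. \textbf{9} (1956), 543--550.

\end{thebibliography}

\end{document}
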